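\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}

\begin{document}
\title[Multilinear operators singular along an arbitrary subspace]{Multilinear operators singular along an arbitrary subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to endpoints, the subspaces and the exponents for which all multilinear Mikhlin multipliers on $\R^d$ singular along the subspace are bounded. The answer is a dimension condition of Brascamp--Lieb type. No non-degeneracy is assumed. For generic subspaces of rank at least two we obtain the exact range of exponents.
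\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $n\ge3$ and $d\ge1$, and put
$$\Gamma:=\{\xi=(\xi_1,\dots,\xi_n)\in(\R^d)^n:\xi_1+\dots+\xi_n=0\},\qquad \pi_i\xi:=\xi_i .$$
A bounded function $M$ on $\Gamma$ defines a form and an operator on Schwartz functions by
$$\Lambda_M(F_1,\dots,F_n):=\int_\Gamma M(\xi)\prod_{i=1}^n\widehat{F_i}(\xi_i)\,d\xi_1\cdots d\xi_{n-1}=\int_{\R^d}T_M(F_1,\dots,F_{n-1})F_n .$$
Let $\Gamma'$ be a proper subspace of $\Gamma$, of dimension $k$ and \emph{rank} $k/d$. We consider multipliers with
\begin{equation}\label{symbol}
|\partial^\alpha M(\xi)|\lesssim_\alpha\dist(\xi,\Gamma')^{-|\alpha|},\qquad \xi\in\Gamma\setminus\Gamma',
\end{equation}
and exponents $\vec p=(p_1,\dots,p_n)$ with
$$1<p_1,\dots,p_{n-1}\le\infty,\qquad \frac1p:=\sum_{i<n}\frac1{p_i}>0,\qquad \frac1{p_n}:=1-\frac1p .$$
We allow $p<1$. Call $\vec p$ \emph{admissible} for $\Gamma'$ if $T_M:L^{p_1}\times\dots\times L^{p_{n-1}}\to L^p$ is bounded for every $M$ obeying \eqref{symbol} for all $\alpha$. For a subspace $V\subseteq\Gamma'$ define
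$$\Delta(V):=\sum_{i=1}^n\vartheta_i\dim\pi_iV-\dim V,\qquad \vartheta_i:=\min\Big\{\frac12,\,1-\frac1{p_i}\Big\}.$$
Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma'$ be any proper subspace of $\Gamma$.
\begin{itemize}
\item[(a)] The tuple $\vec p$ is admissible for $\Gamma'$ if
\begin{equation}\label{BL}
\Delta(V)>0\quad\text{for every nonzero subspace }V\subseteq\Gamma'.
\end{equation}
\item[(b)] It is not admissible if $\Delta(V)<0$ for some $V\subseteq\Gamma'$.
\end{itemize}
\end{theorem}

In the locally $L^2$ case, where all $p_i\ge2$, condition \eqref{BL} reads $2\dim V<\sum_i\dim\pi_iV$. We can also treat many borderline cases.

\begin{theorem}\label{border}
Suppose that $\Delta(V)=0$ for some nonzero $V\subseteq\Gamma'$, and let $\cL:=\{i:\vartheta_i<1/2,\ \pi_iV\ne0\}$. Then $\vec p$ is not admissible in each of the following cases:
\begin{itemize}
\item[(i)] $\pi_iV=\R^d$ for all $i$;
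\item[(ii)] $\cL\neq\emptyset$, and the spaces $\pi_iV$, $i\in\cL$, coincide;
\item[(iii)] $p\ge1$, and there is a lattice in $\R^d$ such that every $\pi_iV$ is spanned by lattice vectors.
\end{itemize}
\end{theorem}

\begin{corollary}\label{iff}
Let $p\ge1$. Then \eqref{BL} holds if and only if $\vec p$ is admissible for all subspaces in some neighborhood of $\Gamma'$ in the Grassmannian of $\Gamma$. If $d=1$, or if $\Gamma'$ is spanned by rational vectors, then \eqref{BL} holds if and only if $\vec p$ is admissible for $\Gamma'$.
\end{corollary}

We do not settle the borderline cases outside Theorem \ref{border}. For $p\ge1$ they arise only when $\cL=\emptyset$ and the configuration $(\pi_iV)_i$ is irrational.

For generic subspaces the condition becomes explicit.

\begin{theorem}\label{generic}
Let $k\ge1$ and $\Theta:=\vartheta_1+\dots+\vartheta_n$.
\begin{itemize}
\item[(a)] If $\Theta>k/d$ and $\Theta\ge2$, or if $k\le d$ and $\Theta>1$, then $\vec p$ is admissible for almost every $\Gamma'$ of dimension $k$.
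\item[(b)] If $\Theta\le k/d$, or if $n=3$ and $k>d$, then $\vec p$ is admissible for no $\Gamma'$ of dimension $k$.
\end{itemize}
\end{theorem}

Thus for generic $\Gamma'$ of rank $k/d\ge2$ or $k/d=1$, admissibility is equivalent to $\Theta>k/d$, that is, to
\begin{equation}\label{range}
\sum_{i\in S}\frac1{p_i}<\frac{n+|S|}2-\frac kd\qquad\text{for all }S\subseteq\{1,\dots,n\}.
\end{equation}
In the locally $L^2$ case, generic subspaces are good exactly when $k/d<n/2$ if $n\ge4$, and exactly when $k\le d$ if $n=3$.

The subject goes back to the work of Lacey and Thiele \cite{LT} on the bilinear Hilbert transform. For $d=1$ and non-degenerate $\Gamma'$, Muscalu, Tao and Thiele \cite{MTT} proved bounds in the range \eqref{range}. Demeter, Pramanik and Thiele \cite{DPT} introduced operators of fractional rank, and stated locally $L^2$ bounds for generic $\Gamma'$ with $k/d<n/2$.

Zhang \cite{Z} observed that the non-degeneracy condition used in \cite{DPT} for $k/d>(n-1)/2$ is never satisfied, and recovered this case for generic $\Gamma'$ when $n>10d^3$. He also went beyond the locally $L^2$ range. For $k/d\le(n-1)/2$ his range is expressed in terms of the rank rounded up to an integer or to $(n-1)/2$. Theorem \ref{generic} replaces $n>10d^3$ by $n\ge4$ and involves no rounding. It also shows that the statement in \cite{DPT} is false for $n=3$ and $d<k<3d/2$.

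Degenerate subspaces were recently treated for $d=1$ by Vandanjon \cite{V}, and Theorem \ref{main}(a) for $d=1$ is essentially her result. Unbounded multipliers were known for certain subspaces of large dimension \cite{Mu,K1}, for degenerate lines \cite{K2,V}, and for $n=3$, $d=1$, $p<2/3$, by a construction going back to Lacey (see \cite{CDO}). Endpoint estimates at $p=2/3$ are studied in \cite{DP,Hu}. Our counterexamples are not invariant under translations along $\Gamma'$. They therefore say nothing against particular kernel operators of rank $n/2$, such as the trilinear and triangular Hilbert transforms, for which bounds were announced in \cite{O1,O2}.

Theorem \ref{main}(a) follows from a sparse bound, which we state in terms of a maximal function. The singular set may even be a Lipschitz graph, as in the bilinear results of \cite{CHL}. Write $\langle F\rangle_{Q,q}:=(|Q|^{-1}\int_Q|F|^q)^{1/q}$ for a cube $Q$.

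\begin{theorem}\label{sparse}
Let $0<\theta_i<1/2$ and $q_i>1/(1-\theta_i)$, and assume that
\begin{equation}\label{BLtheta}
\dim V<\sum_{i=1}^n\theta_i\dim\pi_iV\quad\text{for every nonzero }V\subseteq\Gamma'.
\end{equation}
There is $\epsilon>0$ with the following property. Let $\Sigma\subset\Gamma$ be a nonempty closed set such that
\begin{equation}\label{cone}
\dist(\gamma-\gamma',\Gamma')\le\epsilon|\gamma-\gamma'|,\qquad\gamma,\gamma'\in\Sigma,
\end{equation}
and let $M$ satisfy \eqref{symbol}, with $\Sigma$ in place of $\Gamma'$, up to a finite order depending on $n$ and $d$. Then
\begin{equation}\label{sp}
|\Lambda_M(F_1,\dots,F_n)|\lesssim\int_{\R^d}\sup_{Q\ni x}\prod_{i=1}^n\langle F_i\rangle_{Q,q_i}\,dx
\end{equation}
for Schwartz $F_1,\dots,F_{n-1}$ and $F_n\in L^1\cap L^\infty$.
\end{theorem}

We follow the strategy of \cite{DPT}. The form is discretized in Section \ref{s:disc}, tiles are organized into trees in Section \ref{s:trees}, and the number of vector trees above each point is estimated in Section \ref{s:count}. The main new step is in this last estimate. The Cauchy--Schwarz arguments of \cite{DPT,Z} are replaced by a discrete Brascamp--Lieb inequality for finite subsets of Lipschitz graphs, which we prove using entropy. The passage to \eqref{sp} in Section \ref{s:proof} follows the pattern of \cite{CDO,BM}. Section \ref{s:counter} contains the counterexamples, and Section \ref{s:gen} treats generic subspaces.

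\section{Discretization}\label{s:disc}

We write $e(t)=e^{2\pi it}$. The Euclidean and maximum norms are $|\cdot|$ and $|\cdot|_\infty$, and $|\cdot|$ also denotes measure and cardinality. Put $D:=10nd$. For a cube $I$ with center $c_I$ and side length $\ell(I)$, set
$$\chi_I(x):=\Big(1+\frac{|x-c_I|}{\ell(I)}\Big)^{-1},\qquad \cA_I(f):=\frac1{|I|}\int|f|\chi_I^D .$$
Note that $\chi_I\lesssim\chi_Q$ when $I\subseteq Q$.

A \emph{tile} is a pair $P=(I_P,\xi_P)$, where $I_P\subset\R^d$ is a dyadic cube of side length $\ell_P$ and $\xi_P\in\ell_P^{-1}\Z^d$. A \emph{wave packet} for $P$ is a function $\varphi$ such that $|\varphi|\le|I_P|^{-1}\chi_{I_P}^{2D}$ and $\widehat\varphi$ is supported in $\xi_P+\ell_P^{-1}[-1,1]^d$. We let $[F]_P$ be the supremum of $|\langle F,\varphi\rangle|$ over these $\varphi$.

Let $A:=5n\sqrt{nd}$, and let $A'>A$ be large in terms of $n,d$. A \emph{multi-tile} is a pair $s=(I_s,\xi_s)$, with $I_s$ dyadic of side length $\ell_s$ and $\xi_s\in\ell_s^{-1}\Z^{dn}$, such that
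\begin{equation}\label{whitney}
\ell_s\Big|\sum_i\xi_{s,i}\Big|_\infty\le n,\qquad A\le\ell_s\dist(\xi_s,\Sigma)\le A' .
\end{equation}
Its components are the tiles $s_i:=(I_s,\xi_{s,i})$. For a set $\bS$ of multi-tiles, let $\bS_i:=\{s_i:s\in\bS\}$ and
$$\Lambda_\bS:=\sum_{s\in\bS}|I_s|\prod_{i=1}^n[F_i]_{s_i}.$$

\begin{lemma}\label{disc}
We have $|\Lambda_M(F_1,\dots,F_n)|\lesssim\sup_\bS\Lambda_\bS$, the supremum being over finite sets of multi-tiles.
\end{lemma}

\begin{proof}
By \eqref{cone} with $\epsilon<1$, the set $\Sigma$ is null in $\Gamma$. Using a regularized distance to $\Sigma$ \cite[Chapter VI]{St}, write $M=\sum_{j\in\Z}M_j$, where $|\partial^\alpha M_j|\lesssim2^{-j|\alpha|}$, and $2A\le2^{-j}\dist(\xi,\Sigma)\le A'-A$ on the support of $M_j$. Extend $M_j$ to $\R^{dn}$ by composing with the orthogonal projection onto $\Gamma$. Take a real smooth $\widehat\phi$ supported in $[-1,1]^d$ with $\sum_{a\in\Z^d}\widehat\phi(\cdot-a)^2=1$, and define $\widehat{\phi_{j,a}}:=\widehat\phi(2^{-j}\cdot-a)$.

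For $a\in\Z^{dn}$, let $K_{j,a}$ be the inverse Fourier transform of $M_j(\xi)\prod_i\widehat{\phi_{j,a_i}}(\xi_i)$. Then $|K_{j,a}(y)|\lesssim2^{jdn}\prod_i(1+2^j|y_i|)^{-2D-d-1}$, and
$$\Lambda_M=\sum_{j,a}\iint K_{j,a}(y)\prod_i(F_i*\phi_{j,a_i})(x-y_i)\,dy\,dx .$$
A term vanishes unless $\xi_s=2^ja$ and $\ell_s=2^{-j}$ satisfy \eqref{whitney}. If $x$ lies in a dyadic cube $I$ of side length $2^{-j}$, then
$$|F_i*\phi_{j,a_i}(x-y_i)|\lesssim(1+2^j|y_i|)^{2D}[F_i]_{(I,2^ja_i)} .$$
Now integrate in $y$ and in $x\in I$, and sum over $I$.
\end{proof}

Theorem \ref{sparse} is thus reduced to its discrete version.

\begin{theorem}\label{model}
Under the hypotheses of Theorem \ref{sparse}, $\Lambda_\bS$ is bounded by a constant times the right-hand side of \eqref{sp}, uniformly over finite sets $\bS$ of multi-tiles.
\end{theorem}

A large power of two $K$ will be fixed in Section \ref{s:count}. After splitting $\bS$ into $O_K(1)$ classes, we assume from now on that
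\begin{itemize}
\item[(s1)] $\ell_{s'}<\ell_s$ implies $K\ell_{s'}\le\ell_s$;
\item[(s2)] $s\ne s'$ and $I_s=I_{s'}$ imply $|\xi_s-\xi_{s'}|>K/\ell_s$.
\end{itemize}

\section{Trees}\label{s:trees}

The arguments of this section are standard \cite{LT,MTT}. We include them because we need a local version, in which the width of the trees is a parameter.

Fix a finite set $\bS$ of multi-tiles. Let $\cI:=\{I_s:s\in\bS\}$, and suppose that these cubes lie in a dyadic cube $Q_0$. Fix a function $F$ with $|F|\le1_E$, and put $a:=\max_{I\in\cI}\cA_I(1_E)$. Below, $\bP$ is a set of tiles with cubes in $\cI$, contained in one of the sets $\bS_i$. We take $4\le R\le K$, and constants may depend on $R$.

A \emph{top} is a pair $(J,\eta)\in\cI\times\R^d$. It determines the \emph{tree}
$$\bT_R(J,\eta):=\{P:I_P\subseteq J,\ \ell_P|\xi_P-\eta|_\infty\le R\}.$$
The \emph{lacunary part} $\bT^{\rm lac}_R(J,\eta)$ consists of those tiles of the tree with $\ell_P|\xi_P-\eta|_\infty\ge4$. Define
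$$\size_R(\bP):=\sup_{(J,\eta)}\Big(\frac1{|J|}\sum_{P\in\bP\cap\bT_R^{\rm lac}(J,\eta)}|I_P|[F]_P^2\Big)^{1/2}.$$
This increases with $R$. Every tile $P$ lies in the lacunary part of a tree with $J=I_P$, so $[F]_P\le\size_R(\bP)$ for $P\in\bP$. For a family $\cF$ of tops we write $N_\cF:=\sum_{(J,\eta)\in\cF}1_J$. We say that $\cF$ \emph{$R$-covers} $\bP$ if $\bP\subseteq\bigcup_{\cF}\bT_R(J,\eta)$.

For each $P$, choose a wave packet $\varphi_P$ with $|\langle F,\varphi_P\rangle|\ge[F]_P/2$. To localize to a cube $Q\in\cI$ we use the polynomial $w_Q:=(1+|x-c_Q|^2/\ell(Q)^2)^{D/2}$. If $I_P\subseteq Q$, then $w_Q\varphi_P$ obeys the same Fourier support condition as $\varphi_P$, and
\begin{equation}\label{loc}
|w_Q\varphi_P|\lesssim|I_P|^{-1}\chi_{I_P}^D,\qquad\|F/w_Q\|_1+\|F/w_Q\|_2^2\lesssim a|Q| .
\end{equation}

\begin{lemma}\label{sizebound}
We have $\size_R(\bP)\lesssim a$.
\end{lemma}

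\begin{proof}
Fix a top $(J,\eta)$. For $P\in\bP\cap\bT^{\rm lac}_R(J,\eta)$, the function $\psi_P(x):=e(-\eta\cdot x)w_J(x)\varphi_P(x)$ has mean zero. By \eqref{loc} and Bernstein's inequality, $|\psi_P|+\ell_P|\nabla\psi_P|\lesssim|I_P|^{-1}\chi_{I_P}^D$. There are $O(1)$ such tiles for each cube. By Calder\'on--Zygmund theory, the square function $f\mapsto(\sum_P|\langle f,\psi_P\rangle|^21_{I_P})^{1/2}$ is of weak type $(1,1)$. Applying it to $f=e(-\eta\cdot x)F/w_J$ gives
$$\Big\|\Big(\sum_{P\in\bP\cap\bT^{\rm lac}_R(J,\eta)}[F]_P^21_{I_P}\Big)^{1/2}\Big\|_{1,\infty}\lesssim a|J| .$$
For fixed $\eta$ this holds for all $J\in\cI$. The John--Nirenberg inequality for square functions \cite[Chapter 2]{MS} upgrades this family of $L^{1,\infty}$ bounds to the corresponding $L^2$ bounds.
\end{proof}

\begin{lemma}\label{select}
If $\size_R(\bP)\le2\lambda$, there is a family $\cF$ of tops such that the tiles of $\bP$ outside $\bigcup_\cF\bT_R(J,\eta)$ have $\size_R$ at most $\lambda$, and
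\begin{equation}\label{carleson}
\sum_{(J,\eta)\in\cF,\ J\subseteq Q}|J|\lesssim\lambda^{-2}a|Q|\qquad\text{for all dyadic }Q.
\end{equation}
\end{lemma}

\begin{proof}
The selection has $2d$ stages, one for each sign and each coordinate $c$. We describe the stage with the positive sign. For a top $(J,\eta)$, let $T$ be the set of remaining tiles in $\bT_R(J,\eta)$ with $\ell_P(\xi_P-\eta)_c\ge4$. Among the tops for which
$$\sum_{P\in T}|I_P|[F]_P^2\ge\frac{\lambda^2|J|}{2d},$$
select one with $\eta_c$ maximal. This is possible by compactness. Denote it by $(J_T,\eta_T)$, remove all of $\bT_R(J_T,\eta_T)$, and repeat. After all stages the size is at most $\lambda$. It suffices to prove \eqref{carleson} for one stage and for $Q\in\cI$, since a general $Q$ is handled through the maximal cubes of $\cI$ inside it.

The selected sets have the following property:
\begin{equation}\label{disj}
P\in T,\ P'\in T',\ \ell_{P'}<\ell_P,\ |\xi_P-\xi_{P'}|_\infty\le2/\ell_{P'}\ \Longrightarrow\ I_{P'}\cap J_T=\emptyset .
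\end{equation}
Indeed, (s1) and $R\le K$ give $|\eta_T-\xi_{P'}|_\infty\le3/\ell_{P'}$. Hence $(\eta_{T'})_c<(\eta_T)_c$, so $T$ was selected before $T'$. If $I_{P'}$ were contained in $J_T$, then $P'$ would have been removed at that time.

Now keep only the sets $T$ with $J_T\subseteq Q$. Summing over their tiles, put
$$S:=\sum_P|I_P||\langle F,\varphi_P\rangle|^2\gtrsim\lambda^2\sum_T|J_T|,\qquad g:=\sum_P|I_P|\langle F,\varphi_P\rangle w_Q\varphi_P .$$
Since $S=\langle F/w_Q,g\rangle$, by \eqref{loc} it is enough to show that $\|g\|_2^2\lesssim S$. For $\ell_{P'}\le\ell_P$ we have
$$|I_P||I_{P'}||\langle w_Q\varphi_P,w_Q\varphi_{P'}\rangle|\lesssim\int_{I_{P'}}\chi_{I_P}^D ,$$
and the left side vanishes unless $|\xi_P-\xi_{P'}|_\infty\le1/\ell_P+1/\ell_{P'}$. Pairs of equal scale contribute $O(S)$ by Schur's test.

Fix $P\in T$, and consider the tiles $P'$ with $\ell_{P'}<\ell_P$ that interact with $P$. By \eqref{disj} their cubes lie outside $J_T$. If $P',P''$ are two of them and $\ell_{P''}<\ell_{P'}$, then $|\xi_{P'}-\xi_{P''}|_\infty\le2/\ell_{P''}$, so their cubes are disjoint, again by \eqref{disj}. Each cube occurs at most $5^d$ times. As $[F]_P\le2\lambda$ for all tiles, the pairs of unequal scale contribute at most a constant times
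$$\lambda^2\sum_T\sum_{P\in T}\int_{\R^d\setminus J_T}\chi_{I_P}^D\lesssim\lambda^2\sum_T\sum_{\ell\le\ell(J_T)}\ell\cdot\ell(J_T)^{d-1}\lesssim S,$$
where $\ell$ runs over powers of two.
\end{proof}

Iterating the lemma, and applying the John--Nirenberg inequality to \eqref{carleson}, we obtain the following.

\begin{proposition}\label{decomp}
Apart from tiles with $[F]_P=0$, the set $\bP$ splits into sets $\bP^\lambda$, indexed by the powers of two $\lambda\le\size_R(\bP)$, such that $\size_R(\bP^\lambda)\le2\lambda$ and $\bP^\lambda$ is $R$-covered by a family $\cF^\lambda$ with
$$\langle N_{\cF^\lambda}\rangle_{Q_0,n}\lesssim\lambda^{-2}a .$$
\end{proposition}

A \emph{vector tree} with top $(J,\gamma)\in\cI\times\Sigma$ is a set $\vec\bT\subseteq\bS$ such that $I_s\subseteq J$ and $\ell_s|\xi_s-\gamma|\le R$ for all $s\in\vec\bT$. From now on, the size of a set of $i$th components is computed with $F=F_i$.

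\begin{lemma}\label{tree}
For such a vector tree, $\Lambda_{\vec\bT}\lesssim|J|\prod_i\size_R(\vec\bT_i)$.
\end{lemma}

\begin{proof}
Let $s\in\vec\bT$ and $\zeta:=\ell_s(\xi_s-\gamma)$. By \eqref{whitney}, $|\zeta|\ge A$ and $|\sum_i\zeta_i|_\infty\le n$. So some component has $|\zeta_i|_\infty\ge5n$, and another has $|\zeta_{i'}|_\infty\ge4$. Sort the multi-tiles according to the pair $(i,i')$. Each cube carries $O(1)$ multi-tiles of $\vec\bT$. We may therefore use Cauchy--Schwarz in the indices $i,i'$, and the bound $[F]_P\le\size_R$ in the others.
\end{proof}

\section{Counting trees}\label{s:count}

\subsection{A single scale model}
At a single scale, the task is to bound the cardinality of a finite set $E\subset\Gamma'$ in terms of its projections. The discrete Brascamp--Lieb inequality \cite{CDKSY} gives $|E|\le\prod_i|\pi_iE|^{\theta_i}$. In the multi-scale problem the points only lie near $\Gamma'$, each within an error comparable to its own scale. A constant loss at every scale would be fatal. What can be arranged is that the errors are small compared with the distances between the points, and we show that the inequality then persists with no loss.

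\subsection{The Brascamp--Lieb inequality in a cone}

\begin{theorem}\label{entropy}
Assume \eqref{BLtheta}. There is $\epsilon\in(0,1/2)$ such that
$$|E|\le\prod_{i=1}^n|\pi_iE|^{\theta_i}$$
for every finite set $E\subset\R^{dn}$ with $\dist(\xi-\xi',\Gamma')\le2\epsilon|\xi-\xi'|$ for all $\xi,\xi'\in E$.
\end{theorem}

This fixes the $\epsilon$ of Theorem \ref{sparse}. A different nonlinear discrete inequality, for polynomial maps, is proved in \cite{J}. Our first step is a variant of the Gaussian optimization in \cite{BCCT}.

\begin{lemma}\label{norms}
There are $\epsilon\in(0,1/2)$, a Hilbert norm $\|\cdot\|$ on $\R^{dn}$, and Hilbert norms $\|\cdot\|_i$ on $\R^d$, such that $\|\pi_i\xi\|_i\le\|\xi\|$ for all $\xi$ and $i$, and
\begin{equation}\label{quad}
\|\xi\|^2\le\sum_i\theta_i\|\pi_i\xi\|_i^2\qquad\text{whenever }\dist(\xi,\Gamma')\le2\epsilon|\xi| .
\end{equation}
\end{lemma}

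\begin{proof}
We may assume $k\ge1$. Only finitely many tuples of dimensions occur in \eqref{BLtheta}, so it remains true for $\theta_i':=(1-\delta)\theta_i$ with some $\delta>0$. Let $L_i:\Gamma'\to\pi_i\Gamma'$ be the restriction of $\pi_i$. For self-adjoint operators $G\ge{\rm Id}$ on $\Gamma'$, put
$$\Phi(G):=\sum_i\theta_i'\log\det(L_iGL_i^*)-\log\det G .$$

We claim that $\Phi$ attains its minimum. Take a sequence of operators $G$ with norms tending to infinity, and with eigenvalues $\lambda_1\ge\dots\ge\lambda_k\ge\lambda_{k+1}:=1$. Along a subsequence, the orthonormal eigenbases converge to a basis $e_1,\dots,e_k$. Let $V_j$ be the span of $e_1,\dots,e_j$, and let $S_i$ be the set of $j$ with $L_iV_j\ne L_iV_{j-1}$. The vectors $L_ie_j$, $j\in S_i$, form a basis of $\pi_i\Gamma'$. By the Cauchy--Binet formula, $\det(L_iGL_i^*)\gtrsim\prod_{j\in S_i}\lambda_j$ along the subsequence. Summation by parts gives
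$$\Phi(G)\ge\sum_{j=1}^k\Big(\sum_i\theta_i'\dim\pi_iV_j-j\Big)\log\frac{\lambda_j}{\lambda_{j+1}}-C\ge c\log\lambda_1-C$$
with $c>0$. So the sublevel sets of $\Phi$ are compact, which proves the claim.

At a minimizer $G$, the derivative of $\Phi$ in each positive semidefinite direction is nonnegative. This means that
$$G^{-1}\le\sum_i\theta_i'L_i^*(L_iGL_i^*)^{-1}L_i .$$
Put $\|\gamma\|_0^2:=\langle G^{-1}\gamma,\gamma\rangle$ on $\Gamma'$, and $\|u\|_i^2:=\langle(L_iGL_i^*)^{-1}u,u\rangle$ on $\pi_i\Gamma'$. Then $\|\gamma\|_0^2\le\sum_i\theta_i'\|\pi_i\gamma\|_i^2$. Also $\|\pi_i\gamma\|_i\le\|\gamma\|_0$, because $G^{1/2}L_i^*(L_iGL_i^*)^{-1}L_iG^{1/2}$ is an orthogonal projection.

Extend each $\|\cdot\|_i$ to a Hilbert norm on $\R^d$. For $\gamma\in\Gamma'$ and $\zeta\perp\Gamma'$, define
$$\|\gamma+\zeta\|^2:=(1+\delta)\|\gamma\|_0^2+C|\zeta|^2 .$$
If $C$ is large, every $\pi_i$ is a contraction. Since $(1+\delta)(1-\delta)<1$, the inequality in \eqref{quad} is strict on $\Gamma'\setminus\{0\}$. By continuity and homogeneity it holds in a cone around $\Gamma'$.
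\end{proof}

Let $X$ be a random vector taking finitely many values in a Euclidean space, and let $Z$ be an independent standard Gaussian vector in that space. The Shannon entropy of $X$ is given by the formula of Guo, Shamai and Verd\'u \cite{GSV}:
\begin{equation}\label{immse}
H(X)=\frac12\int_0^\infty m(X,t)\,dt,\qquad m(X,t):=\E\big\|X-\E[X\mid\sqrt tX+Z]\big\|^2 .
\end{equation}
The idea of integrating a comparison of mean square errors comes from \cite{VG}, and the entropy form of the Brascamp--Lieb inequality from \cite{CC}. The point for us is that $m(X,t)$ depends only on differences of values of $X$.

\begin{proof}[Proof of Theorem \ref{entropy}]
Use the Euclidean structures of Lemma \ref{norms}. Let $X$ be uniformly distributed on $E$, and let $Y:=\sqrt tX+Z$. Conditionally on $Y$, let $X'$ be an independent copy of $X$. Since $X-X'\in E-E$, inequality \eqref{quad} gives
$$m(X,t)=\tfrac12\E\|X-X'\|^2\le\sum_i\theta_i\,\tfrac12\E\|\pi_iX-\pi_iX'\|_i^2=\sum_i\theta_i\,\E\big\|\pi_iX-\E[\pi_iX\mid Y]\big\|_i^2 .$$
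As $\pi_i$ is a contraction, the covariance of $\pi_iZ$ is at most the identity. So there is a Gaussian vector $Z_i$, independent of $(X,Z)$, such that $\pi_iZ+Z_i$ is standard. The vector $\E[\pi_iX\mid Y]=\E[\pi_iX\mid Y,Z_i]$ is the best mean square approximation to $\pi_iX$ by a function of $(Y,Z_i)$. In particular, it is at least as good as any function of
$$\pi_iY+Z_i=\sqrt t\,\pi_iX+(\pi_iZ+Z_i).$$
Hence $m(X,t)\le\sum_i\theta_im(\pi_iX,t)$. By \eqref{immse},
$$\log|E|=H(X)\le\sum_i\theta_iH(\pi_iX)\le\sum_i\theta_i\log|\pi_iE| .\qedhere$$
\end{proof}

\begin{corollary}\label{pack}
Put $\kappa:=2+4/\epsilon$, and let $\Xi_i\subset\R^d$ be finite. Suppose that $\gamma_1,\dots,\gamma_m\in\Sigma$ and $r_1,\dots,r_m>0$ satisfy
$$\dist(\gamma_\nu,\Xi_1\times\dots\times\Xi_n)\le r_\nu,\qquad|\gamma_\nu-\gamma_\mu|>\kappa\max(r_\nu,r_\mu)\quad(\nu\ne\mu).$$
Then $m\le\prod_i|\Xi_i|^{\theta_i}$.
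\end{corollary}

\begin{proof}
Choose $\xi^\nu\in\prod_i\Xi_i$ within $r_\nu$ of $\gamma_\nu$. For $\nu\ne\mu$ and $r:=\max(r_\nu,r_\mu)$, we have $|\xi^\nu-\xi^\mu|>4r/\epsilon$. By \eqref{cone},
$$\dist(\xi^\nu-\xi^\mu,\Gamma')\le\epsilon|\xi^\nu-\xi^\mu|+4r\le2\epsilon|\xi^\nu-\xi^\mu| .$$
Apply Theorem \ref{entropy} to the $m$ distinct points $\xi^\nu$.
\end{proof}

\subsection{Construction of the vector trees}
We now fix the remaining constants. Put
$$B:=2\kappa A',\qquad R:=A'+B+1,$$
and let $K$ be a power of two with $K\ge\kappa(A'+\sqrt{nd}\,R)$. The division of the multi-tiles into two types below is modeled on the two stages of the construction in \cite{DPT}.

\begin{proposition}\label{count}
Every $\bS'\subseteq\bS$ splits into a set $\bS^*$ and a family of vector trees with top cubes $J_\nu$, with the following properties.
\begin{itemize}
\item[(a)] If $\cF_i$ $R$-covers $\bS'_i$ for each $i$, then $\sum_\nu1_{J_\nu}\le\prod_iN_{\cF_i}^{\theta_i}$.
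\item[(b)] If $\bS''\subseteq\bS^*$ and $\cF_i$ $4$-covers $\bS''_i$ for each $i$, then $\sum_{s\in\bS''}1_{I_s}\le\prod_iN_{\cF_i}^{\theta_i}$.
\end{itemize}
\end{proposition}

\begin{proof}
For each $s$, pick $\gamma_s\in\Sigma$ with $|\xi_s-\gamma_s|\le A'/\ell_s$. Say that $s^+\in\bS'$ is a \emph{parent} of $s\in\bS'$ if $I_s\subsetneq I_{s^+}$ and $|\gamma_s-\gamma_{s^+}|\le B/\ell_s$. Let $\bS^*$ be the set of multi-tiles without a parent. For every other $s$, fix a parent $s^+$ and put $\beta_s:=\gamma_{s^+}$.

Select $t\in\bS'\setminus\bS^*$ with $\ell_t$ maximal. Remove all $s\in\bS'\setminus\bS^*$ with $I_s\subseteq I_t$ and $|\beta_s-\beta_t|\le1/\ell_s$, and repeat with the remaining multi-tiles. Those removed at one step satisfy $|\xi_s-\beta_t|\le R/\ell_s$, so they form a vector tree with top $(I_t,\beta_t)$.

Fix $x\in\R^d$. In both parts, let $\Xi_i:=\{\eta:(J,\eta)\in\cF_i,\ x\in J\}$, so that $|\Xi_i|\le N_{\cF_i}(x)$.

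(a) Let $t,t'$ be selected in this order, with $x\in I_t\cap I_{t'}$. Then $I_{t'}\subseteq I_t$, and therefore $|\beta_t-\beta_{t'}|>1/\ell_{t'}=\max(1/\ell_t,1/\ell_{t'})$. On the other hand, $x\in I_{t^+}$, and the components of $t^+$ are covered. So by (s1),
$$\dist\Big(\beta_t,\prod_i\Xi_i\Big)\le\frac{A'+\sqrt{nd}\,R}{\ell_{t^+}}\le\frac1{\kappa\ell_t}.$$
Apply Corollary \ref{pack} to the points $\beta_t$, with $r_t=1/(\kappa\ell_t)$.

(b) Let $s,s'\in\bS''$ be distinct, with $x\in I_s\subseteq I_{s'}$. Then $|\gamma_s-\gamma_{s'}|>B/\ell_s$. If $I_s\ne I_{s'}$ this holds because $s$ has no parent, and otherwise it follows from (s2) and $K\ge B+2A'$. Also
$$\dist\Big(\gamma_s,\prod_i\Xi_i\Big)\le\frac{A'+4\sqrt{nd}}{\ell_s}\le\frac{2A'}{\ell_s}.$$
Apply Corollary \ref{pack} to the points $\gamma_s$, with $r_s=2A'/\ell_s$.
\end{proof}

\section{Proof of Theorems \ref{model} and \ref{main}(a)}\label{s:proof}

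Since $1/(1-\theta_i)<2$, we may assume that $q_i\le2$.

\begin{proposition}\label{local}
If the cubes of $\bS$ lie in a dyadic cube $Q_0$, then
$$\Lambda_\bS\lesssim|Q_0|\prod_i\max_{s\in\bS}\cA_{I_s}(|F_i|^{q_i})^{1/q_i}.$$
\end{proposition}

\begin{proof}
Suppose first that $|F_i|\le1_{E_i}$, and let $a_i:=\max_s\cA_{I_s}(1_{E_i})$. We claim that
\begin{equation}\label{restricted}
\Lambda_\bS\lesssim|Q_0|\prod_ia_i^{1-\theta_i}.
\end{equation}
Apply Proposition \ref{decomp} with width $R$ to each $\bS_i$. By Lemma \ref{sizebound}, only levels $\lambda_i\lesssim a_i$ occur. Fix $\lambda_1,\dots,\lambda_n$, and apply Proposition \ref{count} to the set $\bS'$ of those $s$ with $s_i\in\bS_i^{\lambda_i}$ for all $i$. By Lemma \ref{tree}, Proposition \ref{count}(a) and H\"older's inequality, the vector trees contribute at most a constant times
\begin{equation}\label{level}
\prod_i\lambda_i\int_{Q_0}\prod_iN_{\cF_i^{\lambda_i}}^{\theta_i}\lesssim|Q_0|\prod_i\lambda_i^{1-2\theta_i}a_i^{\theta_i}.
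\end{equation}

Next apply Proposition \ref{decomp} with width $4$ to each $\bS^*_i$. The levels $\mu_i$ that occur satisfy $\mu_i\le2\lambda_i$. For fixed $\mu_1,\dots,\mu_n$ we have $[F_i]_{s_i}\le2\mu_i$, so Proposition \ref{count}(b) bounds the contribution by a constant times $|Q_0|\prod_i\mu_i^{1-2\theta_i}a_i^{\theta_i}$. Since $\theta_i<1/2$, summing over the $\mu_i$ gives the right side of \eqref{level} again. Summing over $\lambda_i\lesssim a_i$ proves \eqref{restricted}.

In general, normalize so that $\max_s\cA_{I_s}(|F_i|^{q_i})=1$. Split $F_i$ over the sets $E_{i,0}:=\{|F_i|\le1\}$ and $E_{i,m}:=\{2^{m-1}<|F_i|\le2^m\}$, $m\ge1$. Then $\cA_{I_s}(1_{E_{i,m}})\lesssim2^{-mq_i}$. Since $[F]_P$ is sublinear in $F$, \eqref{restricted} gives
$$\Lambda_\bS\lesssim|Q_0|\prod_i\sum_{m\ge0}2^{m}2^{-mq_i(1-\theta_i)}\lesssim|Q_0| .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
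Put $b_i(Q):=|Q|^{-1}\int|F_i|^{q_i}\chi_Q^{D-2d}$. We construct stopping cubes, starting from the maximal cubes of $\bS$. The children of a stopping cube $Q$ are the maximal dyadic $I\subseteq Q$ with $\cA_I(|F_i|^{q_i})>Cb_i(Q)$ for some $i$. On such an $I$, the Hardy--Littlewood maximal function of $|F_i|^{q_i}\chi_Q^{D-2d}$ is $\gtrsim Cb_i(Q)$. So for large $C$ the children cover at most half of $Q$.

Assign each $s\in\bS$ to the smallest stopping cube containing $I_s$. Proposition \ref{local} yields
$$\Lambda_\bS\lesssim\sum_Q|Q|\prod_ib_i(Q)^{1/q_i}.$$
We have $b_i(Q)^{1/q_i}\lesssim\sum_{m\ge0}2^{-m(D-3d)/2}\langle F_i\rangle_{2^mQ,q_i}$. Expand the product, and in each term enlarge all the cubes to the largest one. Since $(D-3d)/2>nd$, we obtain
$$\prod_ib_i(Q)^{1/q_i}\lesssim\sup_{m\ge0}\prod_i\langle F_i\rangle_{2^mQ,q_i}.$$
This is at most the integrand of \eqref{sp} at every point of $Q$. The parts of the stopping cubes not covered by their children are disjoint, and have measure at least $|Q|/2$. The theorem follows.
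\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
By \eqref{BL}, we can choose $0<\theta_i<\vartheta_i$ satisfying \eqref{BLtheta}. Then choose $q_i$ with
$$\frac1{1-\theta_i}<q_i<\frac1{1-\vartheta_i}.$$
We have $q_i<p_i$ for $i<n$, and also for $i=n$ if $p>1$. In the latter case the result follows from \eqref{sp}, H\"older's inequality and the maximal theorem.

Let $p\le1$, and assume that no $F_i$ vanishes identically. Put $T:=T_M(F_1,\dots,F_{n-1})$,
$$b_Q:=\prod_{i<n}\langle F_i\rangle_{Q,q_i},\qquad G(x):=\sup_{Q\ni x}b_Q .$$
Then $\|G\|_p\lesssim\prod_{i<n}\|F_i\|_{p_i}$, and $G$ is locally bounded below. If $|F_n|\le G^{p-1}$ and $x\in Q$, then $b_Q\langle F_n\rangle_{Q,q_n}\le b_Q^p\le G(x)^p$. Thus \eqref{sp} gives $\int|T|G^{p-1}\lesssim\int G^p$. By H\"older's inequality,
$$\int|T|^p\le\Big(\int|T|G^{p-1}\Big)^p\Big(\int G^p\Big)^{1-p}\lesssim\int G^p .\qedhere$$
\end{proof}

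The same proof gives these $L^p$ bounds for every singular set $\Sigma$ obeying \eqref{cone}.

\section{Counterexamples}\label{s:counter}

Throughout this section we assume that $\vec p$ is admissible for $\Gamma'$. Let $V\subseteq\Gamma'$ be nonzero, and put
$$v:=\dim V,\qquad W_i:=\pi_iV,\qquad d_i:=\dim W_i .$$
Admissibility is preserved by linear changes of variables in $\R^d$. When $p\ge1$, duality shows that it is also preserved by permutations of the $n$ indices. In particular we can always arrange that $p\le2$, so that $\vartheta_n=1/2$.

By the uniform boundedness principle, the norm of $T_M$ is controlled by the constants in \eqref{symbol}. For smooth compactly supported $M$, the same bound holds for trigonometric polynomials $f_i$ on $\mathbb T^d=\R^d/\Z^d$. This is the usual transference: apply $T_M$ to the functions $f_i(x)\psi(x/L)$, with $\psi$ Schwartz, and let $L\to\infty$. All norms below are taken on $\mathbb T^d$.

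\subsection{A testing inequality}
For $i<n$, let $Y_i\supseteq W_i$ be a rational subspace of $\R^d$. Assume that
\begin{equation}\label{offset}
Y:=\{\xi\in\Gamma:\xi_i\in Y_i\text{ for }i<n\}\not\subseteq\Gamma' .
\end{equation}
Let $C_0$ be the covering radius of the lattice $Y\cap\Z^{dn}$ in $Y$, and fix $\eta\in Y$ with $\dist(\eta,\Gamma')=C_0+n$. For $N\ge1$, let $\Omega(N)$ be the set of points of this lattice within distance $C_0$ of $\eta+\{\gamma\in V:|\gamma|\le N\}$. Then
$$|\Omega(N)|\gtrsim N^v,\qquad|\pi_i\Omega(N)|\lesssim N^{d_i},\qquad n\le\dist(a,\Gamma')\lesssim1\quad(a\in\Omega(N)).$$

Fix smooth functions $\omega_i$ compactly supported in $\{|\zeta|<1/2\}\subset\R^d$. Put $N=2^m$ and $N_j:=2^{-j}N$, where $j$ ranges over a subset of $\{0,\dots,m\}$. We say that a trigonometric polynomial $f$ has \emph{$(i,j)$-profile} $h$ if, for every $a\in\pi_i\Omega(N_j)$, the Fourier multiplier $\omega_i(2^{-j}\cdot-a)$ maps $f$ to $\sigma_{i,j}(a)e(2^ja\cdot x)h(x)$, for some constant with $|\sigma_{i,j}(a)|=1$.

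\begin{lemma}\label{test}
Suppose that $f_{i,j}$ has $(i,j)$-profile $h_{i,j}$ for all $i<n$ and all $j$. If $f_{i,j}=f_i$ does not depend on $j$, put $A_i:=\|f_i\|_{p_i}$. Otherwise put $A_i:=\|\sum_j|f_{i,j}|\|_{p_i}$. Then
$$\Big\|\Big(\sum_jG_j^2\Big)^{1/2}\Big\|_p\lesssim\prod_{i<n}A_i,\qquad\text{where }G_j:=N_j^{v-d_n/2}\prod_{i<n}|h_{i,j}| .$$
\end{lemma}

\begin{proof}
For $b\in\pi_n\Omega(N_j)$, let
$$M_{j,b}(\xi):=\sum_{a\in\Omega(N_j),\ a_n=b}\ \prod_{i<n}\overline{\sigma_{i,j}(a_i)}\,\omega_i(2^{-j}\xi_i-a_i),$$
and let $c_{j,b}$ be the number of terms. Each term is supported within $2^jn/2$ of $2^ja$, hence where $\dist(\xi,\Gamma')\sim2^j$. For fixed $j$ these supports are disjoint. So the sums $\sum_{j,b}\pm M_{j,b}$ obey \eqref{symbol} uniformly. Moreover,
$$|T_{M_{j,b}}(f_{1,j},\dots,f_{n-1,j})|=c_{j,b}\prod_{i<n}|h_{i,j}|,\qquad\sum_bc_{j,b}^2\ge\frac{|\Omega(N_j)|^2}{|\pi_n\Omega(N_j)|}\gtrsim N_j^{2v-d_n}.$$
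Apply the multiplier $\sum_{j,b}\pm M_{j,b}$ to the inputs $f_i$ or $\sum_j\pm f_{i,j}$, according to the case, with all signs independent. Use Khintchine's inequality for products of independent signs. In the resulting square function, keep only the terms in which all the indices $j$ agree.
\end{proof}

Let $\psi\in C_c^\infty(\R^d)$ equal $1$ on a sufficiently large ball, and let $P_i$ be the orthogonal projection onto $W_i$. For $\tau\in\{0,1\}$ define
$$g^\tau_{i,N}(x):=\sum_{u\in\Z^d}\psi(P_iu/N)\,\psi(u-P_iu)\,e\big(\tau|P_iu|^2/N+u\cdot x\big).$$
The Fourier coefficients have modulus one on $\pi_i\Omega(N)$. By Poisson summation, $\|g^0_{i,N}\|_1\lesssim1$, and clearly $\|g^0_{i,N}\|_\infty\lesssim N^{d_i}$. Stationary phase gives
$$\Big|\int_{W_i}\psi(u/N)e(|u|^2/N+u\cdot x)\,du\Big|\lesssim N^{d_i/2}(1+|P_ix|)^{-d-1},$$
so Poisson summation also controls $g^1_{i,N}$. Altogether,
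\begin{equation}\label{blocks}
\|g^0_{i,N}\|_{p_i}\lesssim N^{d_i(1-1/p_i)},\qquad\|g^1_{i,N}\|_\infty\lesssim N^{d_i/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Arrange that $p\le2$. Take $Y_i=\R^d$, $\omega_i(0)=1$, and only the level $j=0$. Let $f_i=g^0_{i,N}$ if $p_i<2$, and $f_i=g^1_{i,N}$ otherwise. All profiles equal $1$. Lemma \ref{test} and \eqref{blocks} give $N^{v-d_n/2}\lesssim\prod_{i<n}N^{\vartheta_id_i}$. Letting $N\to\infty$, we get $\Delta(V)\ge0$.
\end{proof}

\subsection{The borderline case with $\cL\ne\emptyset$}
We now assume $\Delta(V)=0$ and prove Theorem \ref{border}(ii). Arrange that $p\le2$, so that $n\notin\cL$. Arrange also that $W_i=W:=\R^w\times\{0\}$ for $i\in\cL$. Take $Y_i=W$ for $i\in\cL$, and $Y_i=\R^d$ otherwise.

To check \eqref{offset}, take $i\in\cL$ and $0\ne u\in W$. The vector with entries $\xi_i=u$, $\xi_n=-u$, and zero elsewhere lies in $Y$. It is not in $\Gamma'$, since its span would have $\Delta=\vartheta_i-1/2<0$.

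Let all $\omega_i$ equal one function $\omega\ge0$, with $\omega=1$ on $\{|\zeta|\le1/4\}$. Let $x'\in[-1/2,1/2)^w$ denote the first $w$ coordinates of $x\in\mathbb T^d$. For $3\le j\le m$, put
$$k_j(x):=\sum_{u\in W\cap\Z^d}\omega(2^{-j}u)e(u\cdot x),\qquad\rho_j(x):=2^{-jw}k_{j-2}(x)\sin(2\pi2^{j-3}x_1),$$
with $k_1,k_2$ defined by the same formula. The spectrum of $\rho_j$ lies in $\{|u|\le2^j/4\}$, and
\begin{equation}\label{rho}
|\rho_j(x)|\lesssim\min\big\{2^j|x'|,\ (2^j|x'|)^{-2w}\big\}.
\end{equation}
The sets $E_j:=\{x:2^{-j}/20<x_1\le|x'|\le2^{-j}/10\}$ are disjoint and have measure $\sim2^{-jw}$. On $E_j$ we have $|k_j|\gtrsim2^{jw}$ and $|\rho_j|\gtrsim1$.

For $i\in\cL$, take
$$f_i(x):=N^{-w\vartheta_i}\sum_{u\in W\cap\Z^d}\psi(u/N)e(u\cdot x).$$
Then $A_i\lesssim1$, as in \eqref{blocks}, and $h_{i,j}=N^{-w\vartheta_i}k_j$. For the other $i<n$, take
$$f_{i,j}(x):=h_{i,j}(x)\,g^1_{i,N_j}(2^jx),\qquad h_{i,j}:=2^{jw/p_i}N_j^{-d_i/2}\rho_j .$$
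By \eqref{blocks} and \eqref{rho}, $\sum_j|f_{i,j}|\lesssim\min(|x'|^{-1},N)^{w/p_i}$. Hence $A_i\lesssim m^{1/p_i}$.

In both cases $|h_{i,j}|\gtrsim2^{jw/p_i}N_j^{-\vartheta_id_i}$ on $E_j$. Since $\Delta(V)=0$, we find that $G_j\gtrsim2^{jw/p}$ on $E_j$. Lemma \ref{test} now gives
$$m^{1/p}\lesssim\prod_{i<n,\ i\notin\cL}m^{1/p_i}.$$
This is false for large $m$, because $\cL\ne\emptyset$. Part (ii) is proved.

\subsection{The borderline case with $\cL=\emptyset$}
When $p\ge1$, the set $\cL$ has at most one element. So if $\cL\neq\emptyset$, both (i) and (iii) follow from (ii). We may thus assume $\cL=\emptyset$, which gives $v=\frac12\sum_id_i$. After a change of variables, all the $W_i$ are rational. Take $Y_i=W_i$.

In case (i), $Y=\Gamma$ and \eqref{offset} holds. In case (iii), pick $i$ and $0\ne u\in W_i$. For $i'\ne i$, consider the vector with entries $\xi_i=u$, $\xi_{i'}=-u$, and zero elsewhere. These $n-1$ vectors cannot all lie in $\Gamma'$, since their span would have $\Delta\le n/2-(n-1)<0$. Relabeling a suitable $i'$ as $n$, we obtain \eqref{offset}.

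Let $r_t$, $t\ge0$, be the Rudin--Shapiro sequence. Thus $r_t=\pm1$ according to the parity of the number of pairs of adjacent ones in the binary expansion of $t$. It satisfies
\begin{equation}\label{RS}
\Big|\sum_{0\le t<2^j}r_te(tx)\Big|\le2^{(j+1)/2},\qquad r_{2^ja+t}=r_ar_t\quad(a\ge0,\ 0\le t<2^{j-1}).
\end{equation}
The bound is classical \cite{Ru}, and the identity is immediate from the definition.

Let $u_i:\R^{d_i}\to W_i$ be a linear map taking $\Z^{d_i}$ onto $W_i\cap\Z^d$. Choose $\omega_i$ so that $\omega_i\circ u_i$ is nonzero and supported in $(0,1/2)^{d_i}$. For a large power of two $C$ and for $y_i\in\mathbb T^d$, put
$$f_i(x):=N^{-d_i/2}\sum_{t\in\Z^{d_i}\cap[-CN,CN)^{d_i}}\ \prod_{c=1}^{d_i}r_{t_c+CN}\ e\big(u_i(t)\cdot(x+y_i)\big).$$
If $d_i=0$ this means $f_i=1$, and we take $\omega_i(0)=1$. By \eqref{RS}, $\|f_i\|_\infty\lesssim1$, and $f_i$ has $(i,j)$-profile $\tilde h_{i,j}(\cdot+y_i)$, where
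$$\tilde h_{i,j}(x):=N^{-d_i/2}\sum_{t\in\Z^{d_i}\cap[0,2^j)^{d_i}}\omega_i(2^{-j}u_i(t))\prod_{c}r_{t_c}\ e(u_i(t)\cdot x).$$
The multipliers $\omega_i(2^{-j}\cdot)$ are uniformly bounded on $L^\infty$, so \eqref{RS} gives $\|\tilde h_{i,j}\|_\infty\lesssim N_j^{-d_i/2}$. By Plancherel's theorem, $\|\tilde h_{i,j}\|_2\gtrsim N_j^{-d_i/2}$ for $j$ at least some constant $j_0$.

Let $j_0\le j\le m$. Then $G_j\lesssim1$, while the mean of $G_j^2$ over $(x,y_1,\dots,y_{n-1})$ is $\gtrsim1$. For large $m$, it follows that $\sum_jG_j^2\gtrsim m$ on a set of such tuples of measure $\gtrsim1$. For a suitable choice of the $y_i$, Lemma \ref{test} gives $\sqrt m\lesssim1$. This contradiction completes the proof of Theorem \ref{border}.

\section{Generic and rational subspaces}\label{s:gen}

\begin{proof}[Proof of Theorem \ref{generic}]
(b) If $\Theta\le k/d$, then $\Delta(\Gamma')\le d\Theta-k\le0$. Equality $\Delta(\Gamma')=0$ forces $\pi_i\Gamma'=\R^d$ for all $i$. So Theorem \ref{main}(b) or Theorem \ref{border}(i) applies.

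If $n=3$ and $k>d$, then $\Gamma'$ contains a nonzero vector $(u,-u,0)$. Its span has $\Delta=\vartheta_1+\vartheta_2-1\le0$. Equality forces $p_1,p_2\ge2$, and hence $p\ge1$. So Theorem \ref{main}(b) or Theorem \ref{border}(iii) applies.

(a) If $k\le d$, then for almost every $\Gamma'$ each $\pi_i$ is injective on $\Gamma'$, and $\Delta(V)=(\Theta-1)\dim V$.

For the other case we count parameters, as one does for generic representations of quivers \cite{Sch}. Fix integers $v,d_1,\dots,d_n,u$, and put $S:=\sum_id_i$. Consider the pairs $V\subseteq\Gamma'$ with $\dim V=v$, $\dim\pi_iV=d_i$ and $\dim\sum_i\pi_iV=u$. Such a pair is obtained by choosing, in turn, the space $U=\sum_i\pi_iV$, the spaces $W_i=\pi_iV\subseteq U$, the space $V$ inside the $(S-u)$-dimensional space $\Gamma\cap\prod_iW_i$, and finally $\Gamma'\supseteq V$. In particular $S-u\ge v$, and the pairs form a manifold of dimension at most
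$$u(d-u)+\sum_id_i(u-d_i)+v(S-u-v)+(k-v)\big((n-1)d-k\big).$$
Subtracting the dimension $k((n-1)d-k)$ of the Grassmannian leaves
$$v(k-v)-\sum_i(v-d_i)(d-d_i)-(d-u)(S-u-v).$$
If this is negative, the corresponding $\Gamma'$ form a null set. Hence, for almost every $\Gamma'$, all subspaces $V\subseteq\Gamma'$ satisfy
\begin{equation}\label{euler}
\sum_i\phi(d_i)\le v(k-v),\qquad\phi(t):=(v-t)(d-t).
\end{equation}

Suppose that $\Theta\ge2$ and $\Theta>k/d$, but that $\sum_i\vartheta_id_i\le v$ for some $V\ne0$. The function $\phi$ is convex, nonnegative and decreasing on $[0,\min(v,d)]$. This interval contains all the $d_i$, and also $v/\Theta$. Since $2\vartheta_i\le1$, Jensen's inequality gives
$$\sum_i\phi(d_i)\ge2\sum_i\vartheta_i\phi(d_i)\ge2\Theta\,\phi(v/\Theta)=2v\Big(1-\frac1\Theta\Big)(\Theta d-v)>v(k-v).$$
This contradicts \eqref{euler}. So \eqref{BL} holds, and Theorem \ref{main}(a) applies.
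\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
If \eqref{BL} holds, then every subspace $\Sigma$ close to $\Gamma'$ satisfies \eqref{cone}, and so $\vec p$ is admissible for it.

Conversely, suppose that $\Delta(V)\le0$ for some $V\ne0$. Let $W_i=\pi_iV$, and choose a lattice for which $U=\sum_iW_i$ is rational. Approximate the $W_i$ by rational subspaces $W_i'\subseteq U$ of the same dimensions. These still span $U$. So $\Gamma\cap\prod_iW_i'$ has the same dimension as $\Gamma\cap\prod_iW_i$, and is close to it. It therefore contains a subspace $V'$ close to $V$, and then $\pi_iV'=W_i'$. Extend $V'$ to a subspace $\Gamma''\subset\Gamma$ close to $\Gamma'$. By Theorems \ref{main}(b) and \ref{border}(iii), $\vec p$ is not admissible for $\Gamma''$.

If $d=1$, the lattice condition in Theorem \ref{border}(iii) always holds. Finally, let $\Gamma'$ be rational and suppose that \eqref{BL} fails. Extend $\Delta$ to the complex subspaces of $\Gamma'\otimes\mathbb C$. Since
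$$\Delta(V+V')+\Delta(V\cap V')\le\Delta(V)+\Delta(V'),$$
there is a unique largest minimizer of $\Delta$, and it is nonzero. By uniqueness it is invariant under all field automorphisms of $\mathbb C$, so it is spanned by rational vectors. Their real span is a nonzero rational subspace $V\subseteq\Gamma'$ with $\Delta(V)\le0$. Theorem \ref{main}(b) or Theorem \ref{border}(iii) applies once more.
\end{proof}

\end{document}
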